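\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\A{{\cal A}}
\def\B{{\cal B}}
\def\P{{\cal P}}
\def\F{{\cal F}}
\def\G{{\cal G}}
\def\H{{\cal H}}
\def\N{{\cal N}}
\def\X{{\cal X}}
\def\Sy{{\mathfrak S}}
\def\Tr{{\mathrm{Tr}}}
\def\tr{{\mathrm{tr}}}
\def\id{{\mathrm{id}}}
\def\Sym{{\mathrm{Sym}}}

\title{On the mutual information of symmetric orbifolds:\\ failure of the Ryu--Takayanagi formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We locate the large $N$ phase transition of the vacuum mutual information of two intervals in the symmetric orbifold of a holomorphic conformal net. Whatever the seed, the mutual information stays bounded when the cross ratio $x$ is below $x_0=\cosh^{-2}(\pi/2)=0.158\ldots$, and is of order $N$ when $x>x_0$. The Ryu--Takayanagi formula puts the transition at $1/2$. Hence that formula fails at leading order in the central charge exactly for $x_0<x<1-x_0$, and it does not follow from the sparseness condition of Hartman, Keller and Stoica.
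\end{abstract}

\section{Introduction}

Relative entropy has given a rigorous meaning to many entropy computations in conformal field theory; see \cite{LXr,Xu1,Xu2,Xu3}. Those papers study, among other things, the singular limit in which two intervals touch. Here we study the limit of large central charge, which is the one relevant to holography.

We first explain the problem; definitions are in Section \ref{prelim}. Let $I_\A(x)$ be the vacuum mutual information of two intervals with cross ratio $x$ in a conformal net $\A$ of central charge $c_\A$. For a holographic family of theories with $c_\A\to\infty$, the Ryu--Takayanagi formula \cite{RT} predicts
\begin{equation}\label{RT}
I_\A(x)=\max\Big\{0,\ \frac{c_\A}{6}\ln\frac{x}{1-x}\Big\}+o(c_\A).
\end{equation}
The phase transition at $x=1/2$ was pointed out by Headrick \cite{He}. Hartman \cite{Ha} derived (\ref{RT}), order by order in the cross ratio and through the replica trick, for theories with few light operators. The standard precise version of ``few light operators'' is the sparseness condition of Hartman, Keller and Stoica \cite{HKS}, which we take in the form
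\begin{equation}\label{HKS}
\ln\Tr\, e^{-\beta L_0}=o(c_\A)\qquad\text{for every }\beta>2\pi .
\end{equation}
It gives the thermodynamics of three-dimensional gravity, and it is natural to ask whether it also gives (\ref{RT}).

The basic families satisfying (\ref{HKS}) are the symmetric orbifolds $\Sym^N\P$ of a fixed seed theory $\P$ \cite{DMVV,Ke}. Headrick \cite{He} found evidence that their R\'enyi entropies are the holographic ones. Belin, Keller and Zadeh \cite{BKZ} showed that the third R\'enyi entropy of a sparse theory need not be. That does not decide the von Neumann case, which to our knowledge has remained open. The best rigorous information comes from two theorems of Xu \cite{Xu3}, recalled in Th.~\ref{xu}. For holomorphic nets they show that (\ref{HKS}) implies (\ref{RT}) when $x<x_0$ or $x>1-x_0$, where
$$x_0=\cosh^{-2}(\pi/2)=0.158\ldots$$
Jia \cite{Jia} has likewise observed that the transition cannot occur before $x_0$.

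Our main result, Th.~\ref{main}, is that in symmetric orbifolds it occurs exactly at $x_0$. For every holomorphic seed with a modular invariant character,
$$\liminf_{N\to\infty}\frac1N\, I_{\Sym^N\P}(x)>0\qquad\text{if and only if}\qquad x>x_0 .$$
Consequently (\ref{RT}) fails by a positive multiple of the central charge at every point of $(x_0,1-x_0)$. The seed may be, for example, the Leech lattice net or the Moonshine net. Two copies of $\Sym^N\P$, used as left and right movers, give a modular invariant two-dimensional counterexample. No replica trick is used.

The new part is the lower bound, and its proof in Section \ref{large} has three steps. First, the orbifold state is a state of twist fields in which the $N$ copies on one interval are matched to those on the other by a hidden permutation. We reveal the match for $\epsilon N$ marked copies, at a cost of order $\epsilon N\ln(1/\epsilon)$ (Prop.~\ref{marks}). Second, we add the unmarked copies one at a time. Cycles of length $k$ joining the new copy to a marked one show that it adds about $\epsilon e^{ak}$ to the relative entropy, for some $a>0$, provided $\ln(1/\epsilon)$ is of order $k\ln k$. For large $k$ the gain exceeds the cost. The counting needed here is Lemma \ref{perm}. Third, the gain $e^{ak}$ comes from an operator whose existence for $x>x_0$ we deduce from the Hagedorn growth of the twisted sectors (Th.~\ref{amp}, proved in Section \ref{last}).

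The first two steps are modelled on the use of side information and of the cavity method in statistical inference, for instance in \cite{DAM}. Long cycles also determine the threshold of the planted matching problem \cite{DWXY}. The cancellation argument in Lemma \ref{perm} goes back to Biane \cite{Bi}.

\section{Preliminaries}\label{prelim}

Inner products are linear in the second variable, and $[n]=\{1,\dots,n\}$. We write $\Sy(\Sigma)$ for the group of permutations of a set $\Sigma$.

\subsection{Relative entropy and index}

$S_M(\omega,\phi)$ denotes Araki's relative entropy of two normal states on $M$. Parts (1)--(3) below are in \cite[Ch.~5]{OP}. Part (4) is the case $E_1=\id$ of \cite[Prop.~2.4]{Xu1}.

\begin{theorem}\label{ent}
(1) If $E:M\to M_1$ is a faithful normal conditional expectation and $\phi E=\phi$, then
$S_M(\omega,\phi)=S_{M_1}(\omega,\phi)+S_M(\omega,\omega E)$.

(2) Relative entropy decreases under restriction and is additive on tensor products of pairs of states.

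(3) If $\omega\le K\phi$, then $S(\omega,\phi)\le\ln K$.

(4) Let $\omega$ be given by a cyclic and separating vector for a factor $M$. Let $E':M'\to Q$ be an expectation of finite index onto a subfactor, and $E:Q'\to M$ the dual expectation. Then
$S_{Q'}(\omega,\omega E)+S_{M'}(\omega,\omega E')=\ln\mathrm{Ind}\,E'$.
\end{theorem}

\begin{lemma}\label{hell}
For normal states $\omega,\phi$ on $M$ and $Z\in M$,
$$|\omega(Z)-\phi(Z)|^2\le 4\,S(\omega,\phi)\max\{\omega(Z^*Z),\phi(ZZ^*)\}.$$
\end{lemma}

\begin{proof}
Let $\xi,\xi'$ represent $\omega,\phi$ in the natural cone. Jensen's inequality gives $\langle\xi,\xi'\rangle=\langle\xi,\Delta_{\phi,\omega}^{1/2}\xi\rangle\ge e^{-S(\omega,\phi)/2}$, so $\|\xi-\xi'\|^2\le S(\omega,\phi)$. Now use
$\omega(Z)-\phi(Z)=\langle\xi-\xi',Z\xi\rangle+\langle Z^*\xi',\xi-\xi'\rangle$.
\end{proof}

\subsection{A result on permutations}

For an injection $\iota:\{0,\dots,k\}\to[N]$ let $g_\iota$ be the cycle $(\iota(0)\,\iota(1)\dots\iota(k))$. Fix $m<N$. We call the points of $[m]$ \emph{marked}. A pair of injections $(\iota,\kappa)$ is \emph{rooted} if $\iota(0)=\kappa(0)$ is marked and all their other values are unmarked.

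\begin{lemma}\label{perm}
Let $(\iota,\kappa)$ and $(\iota',\kappa')$ be rooted pairs with $g_\iota^{-1}g_{\iota'}=g_\kappa^{-1}g_{\kappa'}$, and suppose $\iota(q)=\iota'(q)$ for some $q\in[k]$. Then the four maps take at most $2k$ unmarked values. If they take exactly $2k$, then each of these is taken by exactly two of the maps, $\iota(0)=\iota'(0)$, and there is $0\le r<q$ such that
\begin{equation}\label{pattern}
\iota=\kappa,\ \ \iota'=\kappa'\ \text{ on }\{1,\dots,r\},\qquad
\iota=\iota',\ \ \kappa=\kappa'\ \text{ on }\{r+1,\dots,k\}.
\end{equation}
\end{lemma}

\begin{proof}
By the relation, no point is moved by exactly one of the four cycles. So there are at most $2k$ unmarked values, and in case of equality each lies on exactly two cycles. Assume equality from now on.

Suppose $\iota(0)\ne\iota'(0)$. Then no point lies on more than two cycles. A point $p$ on both $g_\iota$ and $g_{\iota'}$ is therefore fixed by $g_\kappa$ and $g_{\kappa'}$. So $g_\iota(p)=g_{\iota'}(p)$, and this point again lies on both cycles. Starting from $\iota(q)$ we find that $\iota(0)$ lies on $g_{\iota'}$, a contradiction.

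Put $j=\iota(0)=\iota'(0)$ and $s_p=(j\ p)$, so that $g_\iota=s_{\iota(k)}\cdots s_{\iota(1)}$. Then $g_\iota^{-1}g_{\iota'}g_{\kappa'}^{-1}g_\kappa=e$ is a word in which each letter $s_p$ that occurs does so exactly twice. In such a word choose a subword $s_pws_p$ with $w$ as short as possible, so that the letters of $w$ are distinct. Suppose $w$ is nonempty, with rightmost letter $s_{p'}$. Applying the letters from right to left, the point $p$ goes to $j$ and then to $p'$. It remains there until after the second $s_p$, and so it never returns to $p$. This is impossible, hence $w$ is empty.

Deleting $s_ps_p$ and repeating, we see that equal letters form a non-crossing pairing. The word consists of four blocks of length $k$, and no pair lies within a block. Let $n_{ab}$ be the number of pairs joining blocks $a$ and $b$. Since the blocks have equal length, $n_{13}=n_{24}$. Pairs of these two kinds would cross, so both numbers vanish. Hence $n_{14}=n_{23}=r$ and $n_{12}=n_{34}=k-r$ for some $r$, which gives (\ref{pattern}). Finally $r<q$, because $\iota(q)=\iota'(q)$.
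\end{proof}

\subsection{Nets}

We refer to \cite{KLM,Xu2} for conformal nets. A net $\A$ has a vacuum space $\H$, a vacuum vector $\Omega$ with vector state $\omega$, and a conformal Hamiltonian $L_0$. Put $Z_\A(\beta)=\Tr\,e^{-\beta L_0}$. Conformal nets are split \cite{MTW}.

We work on the real line, where $I<J$ means that $I$ lies to the left of $J$. Fix $A=(a_1,a_2)$ and $B=(b_1,b_2)$ with $a_2<b_1$. Let $C=(a_2,b_1)$, and let $D$ be the remaining interval, which contains $\infty$. Put $\sigma=\omega_A\otimes\omega_B$ and
$$x=\frac{(a_2-a_1)(b_2-b_1)}{(b_1-a_1)(b_2-a_2)},\qquad
I_\A(x)=S_{\A(A)\vee\A(B)}(\omega,\sigma).$$
The pair $C,D$ has cross ratio $1-x$. The net is \emph{holomorphic} if $(\A(A)\vee\A(B))'=\A(C)\vee\A(D)$. It is then strongly additive \cite{LXt}. Finally let
$$\beta(x)=4\,\mathrm{arcosh}(x^{-1/2}).$$
This function is decreasing, and $\beta(x_0)=2\pi$.

\begin{theorem}[{\cite[Th.~1.1 and 1.2]{Xu3}}]\label{xu}
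Every conformal net satisfies $I_\A(x)\le\ln Z_\A(\beta(x))<\infty$. If $\A$ is holomorphic, then
$$I_\A(x)-I_\A(1-x)=\frac{c_\A}{6}\ln\frac{x}{1-x}.$$
\end{theorem}

For a faithful normal state $\nu$ with GNS vector $\xi_\nu$, put $\|X\|_\nu=\|\Delta_\nu^{1/4}X\xi_\nu\|$. The next lemma is the identity behind the first part of Th.~\ref{xu}.

\begin{lemma}\label{bdl}
Let $\H'\subset\H$ be a closed M\"obius invariant subspace whose projection maps $\A(A)\Omega$ and $\A(B)\Omega$ into themselves. Let $W$ range over the nonzero finite sums $\sum a_ib_i$ with $a_i\in\A(A)$, $b_i\in\A(B)$ and $a_i\Omega,\,b_i^*\Omega\in\H'$. Then
$$\sup_W|\omega(W)|^2/\|W\|_\sigma^2=\Tr_{\H'}\,e^{-\beta(x)L_0}.$$
\end{lemma}

\begin{proof}
By \cite[Prop.~3.1]{BDL}, the closure $T_0$ of $\Delta_B^{-1/4}\Delta_A^{-1/4}$ equals $e^{-\beta(x)L_0/2}$ multiplied on both sides by M\"obius unitaries. We have $\omega(ab)=\langle\Delta_B^{1/4}b^*\Omega,T_0\Delta_A^{1/4}a\Omega\rangle$, and the vectors on either side range over dense subspaces of $\H'$. Since $\Delta_B^{1/4}b^*\Omega=J_B\Delta_B^{1/4}b\Omega$, the norm $\|W\|_\sigma$ is the Hilbert--Schmidt norm of $\sum_i|\Delta_B^{1/4}b_i^*\Omega\rangle\langle\Delta_A^{1/4}a_i\Omega|$. So the supremum is the squared Hilbert--Schmidt norm of $T_0$ on $\H'$.
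\end{proof}

\subsection{Symmetric orbifolds}\label{orb}

\begin{definition}
A \emph{seed} is a holomorphic conformal net $\P$ whose central charge $c$ is a positive multiple of $24$, and whose character $\Tr\,q^{L_0-c/24}=\sum_n\chi(n)q^n$ is invariant under $SL(2,\mathbb Z)$.
\end{definition}

From now on $\H$ is the vacuum space of a seed $\P$, and $G=\Sy([N])$. The orbifold is built from twist fields, as follows.

There is a Hilbert space $\widehat\H=\bigoplus_{g\in G}\H_g$ with $\H_e=\H^{\otimes N}$. It carries a unitary representation $U$ of $G$ which extends the permutation of tensor factors and satisfies $U_h\H_g=\H_{hgh^{-1}}$. Write $h(y)=U_hyU_h^*$. For bounded intervals $I$ there is an isotonous family of $G$-graded von Neumann algebras $\F(I)=\bigoplus_g\F_g(I)$ on $\widehat\H$ with these properties.
\begin{itemize}
\item[(F1)] $\F_g(I)\H_h\subset\H_{gh}$ and $h(\F_g(I))=\F_{hgh^{-1}}(I)$. Restriction to $\H_e$ identifies $\F_e(I)$ with $\P(I)^{\otimes N}$.
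\item[(F2)] If $I<J$, $u\in\F_g(I)$ and $y\in\F(J)$, then $uy=g(y)u$.
\item[(F3)] For $\Sigma\subset[N]$ and $g\in\Sy(\Sigma)$, let $\F_g(I;\Sigma)$ consist of the elements of $\F_g(I)$ which commute with the copies of $\P(I)$ outside $\Sigma$. This space contains a unitary. The algebras $\F(I;\Sigma)=\bigoplus_g\F_g(I;\Sigma)$ and $\F(J;\Sigma')$ commute whenever $\Sigma\cap\Sigma'=\emptyset$.
\end{itemize}
By (F2) and (F3), a permutation which fixes $\Sigma$ pointwise acts trivially on $\F(I;\Sigma)$.

We recall the construction. Since $\P^{\otimes N}$ is holomorphic, for each $g$ and $I$ the algebra $\bigcup_J\P(J)^{\otimes N}$ has an automorphism $\alpha_g$ which is the identity to the left of $I$ and equals $g$ to the right. It is unique up to inner automorphisms \cite{LXt,Mu}. The obstruction in $H^3(G,\mathbb T)$ to choosing $\alpha$ to be an action vanishes because $24$ divides $c$ \cite{EG}.

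In the crossed product by $\alpha$, let $\F_g(I)$ be the set of elements of degree $g$ which commute with the observables to the left of $I$ and implement $g$ on those to the right. Let $h$ act on $\F(I)$ as conjugation by any unitary of $\F_h(J)$ with $J<I$. The space $\widehat\H$ is the GNS space of the vacuum state, extended by zero in degrees $g\neq e$. For $g\in\Sy(\Sigma)$ one can take $\alpha_g$ to be trivial on the other copies, and this gives the unitaries in (F3). For disjoint sets these unitaries commute up to a sign, which is removed by twisting with the Schur multiplier of $G$ if necessary. This is the usual choice, without discrete torsion.

The \emph{symmetric orbifold} $\A_N=\Sym^N\P$ is the net $\F(I)^G$ acting on $\widehat\H^G$. It is a holomorphic conformal net of central charge $Nc$, and it contains $\B_N=(\P^{\otimes N})^G$ with index $N!$. Its character is given by \cite{DMVV}; see \cite{LXt,KLX} for the twisted sectors of nets. The formula is
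\begin{equation}\label{dmvv}
\sum_{N\ge0}p^NZ_{\A_N}(\beta)=\prod_{l\ge1}\prod_{n}\big(1-p^le^{-\beta(n+cl/24)}\big)^{-\chi(ln)}.
\end{equation}
The part of the vacuum space of $\A_l$ which comes from $l$-cycles has character
$$z_l(\beta)=\sum_n\chi(ln)\,e^{-\beta(n+cl/24)}.$$
The following is known \cite{Ke,HKS}; we include the short proof.

\begin{lemma}\label{char}
Put $\gamma(\beta)=\frac c{24}(4\pi^2/\beta-\beta)$. Then $\frac1l\ln z_l(\beta)\to\gamma(\beta)$. For $\beta>2\pi$ the sequence $Z_{\A_N}(\beta)$ is bounded. For $\beta\le2\pi$ we have $\ln Z_{\A_N}(\beta)\le N\gamma(\beta)+O(\sqrt N)$.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma(\beta)$. Modular invariance gives
$$z_l(\beta)\le e^{-\beta cl/24}\sum_n\chi(n)e^{-\beta n/l}=e^{l\gamma}Z_\P(4\pi^2l/\beta)\le e^{l\gamma}Z_\P(4\pi^2/\beta).$$
It also gives $\ln\chi(n)\sim4\pi\sqrt{cn/24}$, by Rademacher's formula. The term of $z_l$ with $n=\lfloor(2\pi/\beta)^2cl/24\rfloor$ is therefore $e^{l\gamma+o(l)}$. This proves the first claim.

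In (\ref{dmvv}) the vacuum contributes $(1-p)^{-1}$, and every other factor has $n+cl/24\ge1$. So $Z_{\A_N}$ increases with $N$, and for $0<p<1$
$$\ln Z_{\A_N}(\beta)\le-N\ln p+(1-e^{-\beta})^{-1}\sum_lp^lz_l(\beta).$$
Let $p\to1$ if $\gamma<0$, and take $p=e^{-\gamma}(1-N^{-1/2})$ otherwise.
\end{proof}

\section{Large $N$ limits}\label{large}

Write $I_N(x)=I_{\A_N}(x)$.

\begin{theorem}\label{main}
Let $\P$ be any seed.

(1) If $x<x_0$, then $I_N(x)$ is bounded in $N$. Moreover $I_N(x_0)=O(\sqrt N)$.

(2) If $x>x_0$, then
$$0<\liminf_{N\to\infty}\frac{I_N(x)}N\le\limsup_{N\to\infty}\frac{I_N(x)}N\le\gamma(\beta(x)).$$
\end{theorem}

\begin{corollary}
The nets $\A_N$ satisfy the sparseness condition (\ref{HKS}). They satisfy the Ryu--Takayanagi formula (\ref{RT}) at $x$ if and only if $x\le x_0$ or $x\ge1-x_0$.
\end{corollary}

\begin{proof}
The first claim is in Lemma \ref{char}. By Th.~\ref{xu}, the difference between $I_N(x)$ and the maximum in (\ref{RT}) is exactly $I_N(\min\{x,1-x\})$.
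\end{proof}

\begin{remark}
{\rm Let $E$ be the vacuum preserving expectation onto $\B_N$, applied on one of the two intervals. By \cite{Xu2}, $S(\omega,\omega E)=I_N(x)-I_{\B_N}(x)$, and this tends to $\ln N!$ as $x\to1$. The character of $\B_N$ involves only the factors with $l=1$ in (\ref{dmvv}), so $I_{\B_N}(x)$ is bounded in $N$ for every $x$. Thus $S(\omega,\omega E)$ also has its large $N$ transition at $x_0$.}
\end{remark}

\begin{remark}
{\rm We do not prove that $I_N(x)/N$ converges, and our lower bound is very small. The proof depends on the Hagedorn growth of the light states, so it says nothing against (\ref{RT}) for theories with a sparser spectrum. We expect the theorem to hold for non-chiral seeds too, but we have not established the facts of Section \ref{orb} for them.}
\end{remark}

All the upper bounds in Th.~\ref{main} follow from Th.~\ref{xu} and Lemma \ref{char}. The rest of the paper proves the lower bound.

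\subsection{The two-interval algebra}

Let $M=\P(A)\vee\P(B)$. The factor $M'\cong\P(C)\otimes\P(D)$ is in standard form on $\H$. So we may identify $\H$ with the tensor product $\H_C\otimes\H_D$ of the standard forms of $\P(C)$ and $\P(D)$, respecting the natural cones. For a permutation $g$, let $\Theta_g$ be the unitary on a tensor power of $\H$ which permutes the factors $\H_D$ and leaves the factors $\H_C$ in place. It preserves the natural cone, and so it normalizes the tensor powers of both $M'$ and $M$.

The algebras $\F(A)$ and $\F(B)$ do not commute. We correct this by setting
$$\G_g=U_g\F_{g^{-1}}(A),\qquad \G_g(\Sigma)=U_g\F_{g^{-1}}(A;\Sigma).$$
By (F1) and (F2), $\G=\bigoplus_g\G_g$ is a $G$-graded von Neumann algebra which commutes with $\F(J)$ for $J>A$. Also $\G_g\H_h\subset\H_{hg^{-1}}$, and $uz=g(z)u$ for $u\in\G_g$ and $z\in\F_e(J)$ with $J<A$. The subalgebras $\G(\Sigma)=\bigoplus_g\G_g(\Sigma)$ commute for disjoint sets. A permutation which fixes $\Sigma$ pointwise acts trivially on $\G(\Sigma)$. Restriction to $\widehat\H^G$ identifies $\G^G$ with $\A_N(A)$.

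Now put
$$\X=\G\otimes\F(B),\qquad \X(\Sigma)=\G(\Sigma)\otimes\F(B;\Sigma).$$
The algebra $\X$ is graded by $G\times G$, and $G\times G$ acts on it. Each homogeneous part $\X_{g,h}$ equals $\X_{e,e}=M^{\otimes N}$ times a unitary. By the split property, $u\otimes y\mapsto uy$ therefore extends to a normal representation of $\X$ on $\widehat\H$. Let $\omega$ be the vacuum state in this representation, and let $\sigma$ be the product of its restrictions to $\G$ and $\F(B)$.

\begin{lemma}\label{X}
(1) The state $\sigma$ is invariant under $G\times G$, the state $\omega$ is invariant under the diagonal subgroup, and $I_N(x)=S_{\X^{G\times G}}(\omega,\sigma)$.

(2) The state $\omega$ vanishes on $\X_{g,h}$ unless $g=h$, and $\sigma$ vanishes there unless $g=h=e$.

(3) For $g\in\Sy(\Sigma)$, restriction to $\H_e$ identifies $\X_{g,g}(\Sigma)$ with $M^{\otimes\Sigma}\Theta_g$, acting on the copies in $\Sigma$.

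(4) Let $Y,Y'\in\X(\Sigma)$ and $z\in M^{\otimes N}$. Then $\omega(YzY')$ is unchanged if $z$ is first replaced by its partial expectation, under $\omega$, in the copies outside $\Sigma$.
\end{lemma}

\begin{proof}
Part (1) is clear, since $\X^{G\times G}=\A_N(A)\otimes\A_N(B)$. Part (2) follows from $\X_{g,h}\H_e\subset\H_{hg^{-1}}$.

Ad (3): An element $X\in\X_{g,g}$ preserves $\H_e$ and commutes with $\P(C)^{\otimes N}$. It satisfies $Xz=g(z)X$ for $z\in\P(J)^{\otimes N}$ with $J<A$ or $J>B$. By strong additivity this holds for all $z\in\P(D)^{\otimes N}$. Hence $X\Theta_g^*\in M^{\otimes N}$. By (F3), $\X_{g,g}(\Sigma)$ is $M^{\otimes\Sigma}$ times a unitary which commutes with the other copies, and the claim follows.

Ad (4): Take $Y,Y'$ homogeneous and $z=z_1\otimes z_2$, where $z_1$ acts on the copies in $\Sigma$ and $z_2$ on the others. Then $YzY'=(Yz_1Y')z_2$, and (2) and (3) apply.
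\end{proof}

\subsection{Marked copies}

Fix $m<N$ and let $G_0=\Sy([N]\setminus[m])$. For $m\le n\le N$ put
$$\N_n=\G([n])\otimes\F(B)^{G_0}.$$
For $n>m$ we define a conditional expectation $E_n:\N_n\to\N_{n-1}$ which acts on the first tensor factor. It discards the degrees that move $n$, which leaves $\G([n-1])\otimes\P(A)$, and then applies $\omega$ to the $n$-th copy $\P(A)$. It preserves $\sigma$. Put
$$d_n=S_{\N_n}(\omega,\omega E_n)\ge0 .$$

\begin{proposition}\label{marks}
$\displaystyle I_N(x)\ \ge\ \sum_{n=m+1}^Nd_n-m\Big(\ln\frac{eN}m+I_\P(1-x)\Big)$.
\end{proposition}

\begin{proof}
On $\G\otimes\F(B)^G$ both $\omega$ and $\sigma$ are invariant under $G\times\{e\}$. By Th.~\ref{ent}(1), their relative entropy on this algebra is $I_N(x)$. Averaging over $\{e\}\times G$ gives a $\sigma$-preserving expectation $\bar E$ from $\N_N$ onto it, and $\omega\le[G:G_0]\,\omega\bar E\le N^m\omega\bar E$. By Th.~\ref{ent}(1),(3),
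$$I_N(x)+m\ln N\ \ge\ S_{\N_N}(\omega,\sigma)=S_{\N_m}(\omega,\sigma)+\sum_{n=m+1}^Nd_n .$$

It remains to bound $S_{\N_m}(\omega,\sigma)$. The algebra $\N_m$ contains $\X([m])$, and hence the crossed product $\bigoplus_{g\in\Sy([m])}M^{\otimes m}\Theta_g$. This crossed product is $Q'$, where $Q$ is the fixed point algebra of the outer action $\mathrm{Ad}\,\Theta$ on $(M')^{\otimes m}$. Let $E'$ be the average over this action. It has index $m!$. The dual expectation $E$ discards the degrees $g\ne e$, so it preserves $\sigma$. The state $(\omega_C\otimes\omega_D)^{\otimes m}$ is invariant under $E'$, so $S(\omega,\omega E')\le mI_\P(1-x)$ by Th.~\ref{ent}(1),(2). Th.~\ref{ent}(4) now gives
$$S_{\N_m}(\omega,\sigma)\ge S_{Q'}(\omega,\omega E)\ge\ln m!-mI_\P(1-x).$$
Since $m!\ge(m/e)^m$, the proof is complete.
\end{proof}

\subsection{Proof of Th.~\ref{main}}

The condition $x>x_0$ enters only through the following theorem about the seed, which we prove in Section \ref{last}. In it the copies are numbered $0,1,\dots,L$, and $\omega$ is the vacuum vector state on $B(\H)$.

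\begin{theorem}\label{amp}
Let $x>x_0$. There are an even integer $L\ge2$ and an operator $V\in M^{\otimes(L+1)}\Theta_{(0\,1\dots L)}$ such that:
\begin{itemize}
\item[(a)] reversing the order of the copies $1,\dots,L$ transforms $V$ into $V^*$;
\item[(b)] $(\id\otimes\sigma^{\otimes L})(V^*V)\le1$ in $M$;
\item[(c)] $T=(\id\otimes\omega^{\otimes L})(V)\in B(\H)$ is positive, and $\|T\|>1$.
\end{itemize}
\end{theorem}

Fix $x>x_0$ and such a $V$, and note that $\|V\|>1$. Since $M\Omega$ is dense, we can choose $a\in M$ with $\|a\|\le1$ such that the top $\Lambda$ of the spectral measure of $T$ in the vector $a\Omega$ is larger than $1$. Then for all integers $u,d\ge0$
\begin{equation}\label{Lambda}
\|T^ua\Omega\|\le\Lambda^u,\qquad\langle a\Omega,T^da\Omega\rangle\ge K_1\Lambda^{3d/4}.
\end{equation}
Here and below $K_1,K_2$ are positive constants that do not depend on $d$ or $N$.

\medskip
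\noindent\emph{Step 1: the test operator.} Let $d\ge2$ and $k=dL$. Divide $1,\dots,k$ into $d$ consecutive blocks of length $L$. Let $V_t$ be $V$ acting on copy $0$ and the $t$-th block, and let $a$ act on copy $0$. Put
$$W=a^*V_d\cdots V_1a\ \in\ M^{\otimes(k+1)}\Theta_{(0\,1\dots k)}.$$
Then $\|W\|\le\|V\|^d$ and $\omega(W)=\langle a\Omega,T^da\Omega\rangle$. By (a), reversing the copies $1,\dots,k$ transforms $W$ into $W^*$.

Fix an injection $\iota_0:\{0,\dots,k\}\to[N]$. Using $\iota_0$ and Lemma \ref{X}(3), regard $W$ as an element of $\X$. For injections $\iota,\kappa$ choose $h,h'\in G$ with $h\iota_0=\iota$ and $h'\iota_0=\kappa$, and let $W_{\iota\kappa}$ be the image of $W$ under $(h,h')$. It does not depend on the choice of $h,h'$, and it has degree $(g_\iota,g_\kappa)$. We use the same notation for the factors of $W$. The image of a factor depends only on the restrictions of $\iota$ and $\kappa$ to the copies on which that factor acts.

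Set
$$\epsilon=(4k)^{-4k}\|V\|^{-2d},\qquad m=\lfloor\epsilon N\rfloor,\qquad q=k/2,$$
and take $N$ large in terms of $d$. For an integer $n$ with $N-N/k\le n\le N$ define
$$Z=\sum W_{\iota\kappa},$$
where the sum is over all rooted pairs $(\iota,\kappa)$ such that $\iota(q)=n$ and $\iota$ takes values in $[n]$. The sum is invariant under $\{e\}\times G_0$, so $Z\in\N_n$. Every $g_\iota$ moves $n$, so $E_n(Z)=0$.

For a rooted pair, $g_\iota=g_\kappa$ forces $\iota=\kappa$. By Lemma \ref{X}(1),(2), only these pairs contribute to $\omega(Z)$, and each contributes $\omega(W)$. Since $m\le N/k$, their number is at least $m(N-2N/k-k)^{k-1}$. As $k\ge4$, this is at least $mN^{k-1}/10$ for large $N$. Hence
\begin{equation}\label{first}
\omega(Z)\ge\tfrac1{10}K_1\,mN^{k-1}\Lambda^{3d/4}.
\end{equation}

\medskip
\noindent\emph{Step 2: the second moments.} We claim that
\begin{equation}\label{second}
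\max\{\omega(Z^*Z),\ \omega E_n(ZZ^*)\}\le2k\|V\|^2\,mN^{2k-1}\Lambda^d .
\end{equation}
By Lemma \ref{X}(2), a term $\omega(W_{\iota\kappa}^*W_{\iota'\kappa'})$ vanishes unless $g_\iota^{-1}g_{\iota'}=g_\kappa^{-1}g_{\kappa'}$. So Lemma \ref{perm} applies.

Consider first the terms with fewer than $2k$ unmarked values. There are at most $(4k)^{4k}$ patterns of coincidences among these values. One value is $n$, so each pattern occurs at most $m^2N^{2k-2}$ times. Each term is bounded by $\|V\|^{2d}$. By the choice of $\epsilon$, these terms contribute at most $mN^{2k-1}$ in total.

The remaining terms satisfy (\ref{pattern}) with $r\le k/2$, and there are at most $kmN^{2k-1}$ of them. To prove the first bound in (\ref{second}) it suffices to show that each is bounded by $\|V\|^2\Lambda^d$. Let $j$ be the common marked point. Put $u=\lfloor r/L\rfloor\le d/2$ and write $W=W^{(3)}W^{(2)}W^{(1)}$, where
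$$W^{(1)}=V_u\cdots V_1a,\qquad W^{(2)}=V_{u+1},\qquad W^{(3)}=a^*V_d\cdots V_{u+2}.$$

By (\ref{pattern}), $W^{(3)}_{\iota\kappa}=W^{(3)}_{\iota'\kappa'}$. So the middle of our product is $(W^{(3)*}W^{(3)})_{\iota\kappa}$, an element of $M^{\otimes N}$. Each unmarked value is taken by exactly two of the four maps. Hence the unmarked copies in this element occur in no other factor, and those used on $A$ are distinct from those used on $B$. Applying $\omega$ to these copies therefore amounts to applying $\id\otimes\sigma\otimes\cdots\otimes\sigma$ to $W^{(3)*}W^{(3)}$. By repeated use of (b), the result is an operator $y\in M$ on copy $j$ with $0\le y\le1$. By Lemma \ref{X}(4), our term equals
$$\omega\big((W^{(1)}_{\iota\iota})^*\;Y\;W^{(1)}_{\iota'\iota'}\big),\qquad Y=(W^{(2)}_{\iota\kappa})^*\,y\,W^{(2)}_{\iota'\kappa'}.$$

The two outer factors have diagonal degree, and hence so does $Y$. By Lemma \ref{X}(3), all three are operators on $\H^{\otimes N}$, and the only copy that any two of them share is $j$. Taking the vacuum expectation in the unmarked copies of the two outer factors, we obtain $\langle\zeta,Y\zeta\rangle$. Here $\zeta$ is the product vector which is $T^ua\Omega$ in copy $j$ and $\Omega$ elsewhere. By (\ref{Lambda}), the absolute value is at most $\|V\|^2\Lambda^{2u}\le\|V\|^2\Lambda^d$, as required.

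For the second bound, note that $Z^*$ is a sum of the same form as $Z$, with $q$ replaced by $q+1$. So we still have $r\le k/2$. The map $E_n$ is a contraction and preserves degrees, so the selection rule and the estimate for the terms with fewer than $2k$ unmarked values are unchanged. In each remaining term, $n$ is not a value of $\kappa$ or $\kappa'$, and the degree of the term fixes $n$. Such a term lies in $\X_{g,g}([N]\setminus\{n\})\otimes\P(A)$ for some $g$. On this space $\omega E_n=\omega$, by Lemma \ref{X}(3). The previous estimate therefore applies, and (\ref{second}) is proved.

\medskip
\noindent\emph{Step 3: conclusion.} Apply Lemma \ref{hell} to the states $\omega$ and $\omega E_n$. By (\ref{first}) and (\ref{second}),
$$d_n\ge K_2\,\frac mN\,\frac{\Lambda^{d/2}}k .$$
This holds for at least $N/k$ values of $n$. For large $N$ we have $N/m\le2/\epsilon$, and Prop.~\ref{marks} gives
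$$I_N(x)\ge m\Big(K_2\frac{\Lambda^{d/2}}{k^2}-\ln\frac{2e}\epsilon-I_\P(1-x)\Big).$$
Now $k=dL$, $\ln(1/\epsilon)=O(d\ln d)$ and $\Lambda>1$. So we can fix $d$ such that the bracket is at least $1$. Then $\liminf_N I_N(x)/N\ge\epsilon>0$. \qed

\subsection{Proof of Th.~\ref{amp}}\label{last}

We use Haagerup's spaces $L^p(M)$ and their trace $\tr$; see \cite{Te}, and \cite{Ju} for tensor products. Normal states are identified with their densities in $L^1$. Thus $\H=L^2(M)$ and $\Omega=\rho^{1/2}$, where $\rho$ is the density of $\omega$.

Let $\tau^{1/2}$ be the vector of the natural cone which represents $\omega_C\otimes\omega_D$ on $M'$. It is a product vector in $\H_C\otimes\H_D$. For $\eta\in\H$, let $R(\eta)$ be the partial trace of $|\eta\rangle\langle\eta|$ over $\H_C$. It is a positive trace class operator on $\H_D$, and it depends continuously on $\eta$. Since $\Omega$ is cyclic for $\P(C)$, the operator $R(\Omega)$ is injective.

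By Lemma \ref{bdl} with $\H'=\H$, the functional $\omega$ on $M$ is bounded for the norm $\|y\|_\sigma=\|\sigma^{1/4}y\sigma^{1/4}\|_2$. Hence $\rho=\sigma^{1/4}\xi\sigma^{1/4}$ for some $\xi\in L^2(M)$, and $\xi\ge0$ by self-duality of the positive cone. The polar decomposition of $\sigma^{1/4}\xi^{1/2}$ then gives
$$\rho^{1/2}=\sigma^{1/4}\mu,\qquad\mu\in L^4(M).$$

\medskip
\noindent\emph{Step 1: a trace formula.} Let $l\ge1$, $g=(0\,1\dots l)$ and $\Theta=\Theta_g$. Let $\theta$ be the automorphism $\mathrm{Ad}\,\Theta$ of $M^{\otimes(l+1)}$, extended to all $L^p$. On $L^2$ it coincides with $\Theta$, and it fixes $\boldsymbol\tau=\tau^{\otimes(l+1)}$. We consider two choices of data:
$$(\nu_0,\mu_0)=(\sigma,\mu)\qquad\text{or}\qquad(\nu_0,\mu_0)=(\rho,\rho^{1/4}).$$
In both cases put $\nu=\nu_0\otimes\sigma^{\otimes l}$ and $\boldsymbol\mu=\mu_0\otimes\mu^{\otimes l}$. Then $\Omega^{\otimes(l+1)}=\nu^{1/4}\boldsymbol\mu=\boldsymbol\mu^*\nu^{1/4}$.

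Let $\delta$ be the relative modular operator given by $\delta^{it}y=\nu^{it}y\,\theta(\nu)^{-it}$. For $X=b\Theta$ with $b\in M^{\otimes(l+1)}$, put $\hat X=\nu^{1/4}b\,\theta(\nu)^{1/4}$. Then
\begin{equation}\label{norms}
\nu(XX^*)=\|\delta^{1/4}\hat X\|^2,\qquad\nu(X^*X)=\|\delta^{-1/4}\hat X\|^2,\qquad\omega(X)=\langle\Xi,\hat X\rangle,
\end{equation}
where $\Xi=\boldsymbol\mu\,\theta(\boldsymbol\mu)^*\in L^2$. The last identity follows from
$\omega(X)=\tr\big(\boldsymbol\mu^*\nu^{1/4}\,b\,\theta(\nu^{1/4}\boldsymbol\mu)\big)$.

Put $\boldsymbol\mu_t=\nu^{it}\boldsymbol\mu\,\boldsymbol\tau^{-it}$. Since $\theta$ fixes $\boldsymbol\tau$, we have $\delta^{it}\Xi=\boldsymbol\mu_t\,\theta(\boldsymbol\mu_t)^*$. By cyclicity of $\tr$,
$$\langle\Xi,\delta^{it}\Xi\rangle=\tr\big(\theta(\boldsymbol\mu_t^*\boldsymbol\mu)\,\boldsymbol\mu^*\boldsymbol\mu_t\big)=\langle\Theta\,\boldsymbol\mu^*\boldsymbol\mu_t,\ \boldsymbol\mu^*\boldsymbol\mu_t\rangle .$$
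Here $\boldsymbol\mu^*\boldsymbol\mu_t=\eta_0(t)\otimes\eta(t)^{\otimes l}$, where
$$\eta_0(t)=\mu_0^*\nu_0^{it}\mu_0\tau^{-it},\qquad\eta(t)=\mu^*\sigma^{it}\mu\,\tau^{-it}$$
are continuous functions with values in $\H$. Since $\Theta$ permutes the factors $\H_D$ cyclically, we obtain
\begin{equation}\label{trace}
\langle\Xi,\delta^{it}\Xi\rangle=\Tr\big(R(\eta_0(t))\,R(\eta(t))^l\big)\ \ge0 .
\end{equation}

\medskip
\noindent\emph{Step 2: $\|R(\eta(0))\|>1$.} Take $\nu_0=\sigma$ and $N=l+1$, and identify $M^{\otimes N}\Theta$ with $\X_{g,g}$. The subspaces of the GNS space of $(\X,\sigma)$ belonging to different degrees are orthogonal, and they are invariant under the modular operator. By (\ref{norms}), the map $X\xi_\sigma\mapsto b\,\theta(\nu)^{1/2}$ is an isometry which carries the modular operator in degree $(g,g)$ to $\delta$. Hence $\|X\|_\sigma=\|\hat X\|$.

Let $W\in\X^{G\times G}$ have components only in those degrees $(h,h')$ where both $h$ and $h'$ are $N$-cycles, and let $X$ be its component of degree $(g,g)$. There are $l!$ such cycles, all conjugate. So Lemma \ref{X} gives
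$$\omega(W)=l!\,\omega(X),\qquad\|W\|_\sigma=l!\,\|X\|_\sigma,$$
and therefore $|\omega(W)|\le\|\Xi\|\,\|W\|_\sigma$. The norm $\|W\|_\sigma$ is the same in $\X$ and in $\X^{G\times G}$, because there is a $\sigma$-preserving expectation between them.

Now apply Lemma \ref{bdl} to $\A_N$, with $\H'$ the part of the vacuum space that comes from $N$-cycles. Together with (\ref{trace}), this gives
$$z_N(\beta(x))\le\|\Xi\|^2=\Tr\,R(\eta(0))^N\le\|R(\eta(0))\|^{N-1}\,\Tr\,R(\eta(0)).$$
Let $N\to\infty$. By Lemma \ref{char}, $\|R(\eta(0))\|\ge e^{\gamma(\beta(x))}$. This exceeds $1$ because $\beta(x)<2\pi$.

\medskip
\noindent\emph{Step 3: an operator with large expectation.} Now take $\nu_0=\rho$, so that $\eta_0(0)=\Omega$. The vectors $\delta^{-1/4}\hat X=b\,\theta(\nu)^{1/2}$ form a core for $\delta^{1/2}$. So (\ref{norms}) and (\ref{trace}) give
\begin{align*}
\sup_{X\neq0}\frac{|\omega(X)|^2}{\nu(X^*X)+\nu(XX^*)}
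&=\langle\Xi,(\delta^{1/2}+\delta^{-1/2})^{-1}\Xi\rangle\\
&=\int_{\mathbb R}\Tr\big(R(\eta_0(t))R(\eta(t))^l\big)\,\frac{dt}{2\cosh\pi t}.
\end{align*}
Choose $1<\lambda<\|R(\eta(0))\|$. Choose also a continuous function $f$ with $0\le f\le1$ which vanishes on $[0,\lambda]$ and equals $1$ at $\|R(\eta(0))\|$. The trace in the integrand is at least
$$\lambda^l\,\Tr\big(R(\eta_0(t))\,f(R(\eta(t)))\big).$$
The last trace is independent of $l$, nonnegative and continuous in $t$. It is positive at $t=0$, because $R(\Omega)$ is injective. So the supremum tends to infinity with $l$. We can therefore fix $l$ and $X\in M^{\otimes(l+1)}\Theta$ such that
$$\nu(X^*X)\le1,\qquad\nu(XX^*)\le1,\qquad|\omega(X)|>2 .$$

\medskip
\noindent\emph{Step 4: normalization.} Define positive elements of $M$ by
$$v=(\id\otimes\sigma^{\otimes l})(X^*X),\qquad w=(\id\otimes\sigma^{\otimes l})(XX^*).$$
Since $\nu_0=\rho$, we have $\omega(v)\le1$ and $\omega(w)\le1$. Let $v$ and $w$ act on copy $0$, and put
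$$Y=(1+w)^{-1/2}X(1+v)^{-1/2},\qquad T_1=(\id\otimes\omega^{\otimes l})(Y).$$
Then $(\id\otimes\sigma^{\otimes l})(Y^*Y)\le1$ and $(\id\otimes\sigma^{\otimes l})(YY^*)\le1$. Moreover
$$2<|\omega(X)|=\big|\langle(1+w)^{1/2}\Omega,\ T_1(1+v)^{1/2}\Omega\rangle\big|\le2\|T_1\|,$$
so $\|T_1\|>1$.

Finally let $L=2l$. Let $Y'$ be $Y$ with its copies $1,\dots,l$ relabelled $2l,2l-1,\dots,l+1$, and put $V=Y'^*Y$. Since $(0\,1\dots l)=(0\ l)\cdots(0\ 1)$, the operator $V$ has degree $(0\,1\dots L)$. Reversing the copies $1,\dots,L$ exchanges $Y$ and $Y'$, which gives (a). Applying $\sigma$ to $V^*V=Y^*Y'Y'^*Y$, first in the copies $l+1,\dots,2l$ and then in the copies $1,\dots,l$, gives (b). And $T=T_1^*T_1$, which gives (c). \qed

\end{document}
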